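\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\epsilon}
\newcommand{\rd}{\partial}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Generic loss of smoothness for axisymmetric Euler flows without swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth finite-energy Euler flows in $\R^3$ that are axisymmetric without swirl. We give an explicit condition on the initial relative vorticity under which all of its H\"older norms, and all $H^s$ norms of the velocity with $s>3$, tend to infinity along a set of times of density one. The condition involves no sign, reflection symmetry or smallness. It holds whenever one nodal domain has infinite volume, and it is generic. This proves the axisymmetric version of Yudovich's conjecture on the loss of smoothness.

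We also prove the axisymmetric version of \v{S}ver\'ak's conjecture: if the vorticity occupies infinite volume, its orbit is not precompact, even modulo translations. For nonnegative vorticity, we obtain growth at a fixed algebraic rate for all large times, on an open and dense set of data.
\end{abstract}

\maketitle

\section{Introduction}

A solution of the incompressible Euler equations can stay smooth for all time and still become rougher and rougher. \textbf{Yudovich's conjecture} \cite{Yu,MSY} holds that this is typical: the vorticity gradient should be unbounded in time for a substantial set of flows, dense enough to approach every steady state. A related \textbf{conjecture of \v{S}ver\'ak} \cite{Sv,DE} predicts that a generic vorticity orbit is not precompact in $L^2$. Both are usually stated in two dimensions. Their natural three-dimensional setting is the class of axisymmetric flows without swirl. There, smooth solutions are global, and the \emph{relative vorticity} $\xi$ is transported exactly as the vorticity is in the plane.

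Alazard and Said \cite{AS} recently proved the planar conjecture of Yudovich in the sense of Baire category. For axisymmetric flows in $\R^3$, the growth results known to us concern particular configurations: perturbations of Hill's vortex \cite{CJ1}, thin rings \cite{GJZ}, and anti-parallel rings \cite{CJ2,GMT,EY,DJMW}. In each of them the vorticity has one sign, either everywhere or on one side of a plane of symmetry.

This paper proves the axisymmetric versions of both conjectures with no such restriction.
\begin{enumerate}
\item \textbf{Loss of smoothness.} An explicit and generic condition on $\xi_0$ forces $\|\nabla\xi(t)\|_{L^\infty}\to\infty$ along a set of times of density one. For example, this happens whenever $\xi_0$ is a nonzero polynomial times a Gaussian.
\item \textbf{Loss of compactness.} If $\{\xi_0\ne0\}$ has infinite volume, then the orbit spends a vanishing fraction of its time in any compact subset of $L^p$, modulo translations. This covers every nonzero real-analytic $\xi_0$ in our class.
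\item \textbf{An open dense set with a uniform rate.} Among nonnegative data, an open and dense set satisfies $\|\nabla\xi(t)\|_{L^\infty}\gtrsim t^{1/2}$ for all large $t$.
\end{enumerate}
The method develops an idea of Guo, Jeong and Zhao \cite{GJZ}: a weighted axial moment controls the speed of a vortex core for all time, and dilute vorticity cannot keep up with the core.

\subsection{Axisymmetric Euler equation}

Write $x=(x',z)\in\R^2\times\R$ and $r=|x'|$. We study solutions of
\[
\rd_tu+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0
\]
of the form $u=u^r(r,z,t)\mathbf e_r+u^z(r,z,t)\mathbf e_z$. The vorticity is $\Omega=\nabla\times u=w\,\mathbf e_\theta$, where $w=\rd_zu^r-\rd_ru^z$. The relative vorticity $\xi=w/r$ satisfies
\[
\rd_t\xi+u\cdot\nabla\xi=0 .
\]

We call an initial datum \emph{admissible} if $u_0\in H^4(\R^3)$ is nonzero, divergence free and of the above form, and $\xi_0\in L^1(\R^3)$. Such a datum generates a unique global solution $u\in C(\R;H^4)\cap C^1(\R;H^3)$ of the same form \cite{UY,SY,Da}. Its flow map $X_t=(X_t',X^z_t)$ is a volume-preserving diffeomorphism of $\R^3$, and $\xi(X_t(x),t)=\xi_0(x)$. The quantities
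\[
E:=\|u(t)\|_{L^2(\R^3)}^2,\qquad \Lambda:=\|\xi(t)\|_{L^1(\R^3)}
\]
are conserved. So are $\|\xi(t)\|_{L^\infty}$ and, when $r^2\xi_0\in L^1$, the impulse $P:=\int_{\R^3}r^2\xi\,dx$.

\subsection{Main results}

A set $\cG\subset[0,\infty)$ has \emph{density zero} if $|\cG\cap[0,T]|=o(T)$ as $T\to\infty$. A function $F(t)$ \emph{diverges in density} if $\{F\le M\}$ has density zero for every $M$. Equivalently, $F(t)\to\infty$ along a set of times of density one.

Let $\osc_\delta f:=\sup_{|x_1-x_2|\le\delta}|f(x_1)-f(x_2)|$. For a modulus of continuity $\mm$, set $[f]_\mm:=\sup_{\delta>0}\osc_\delta f/\mm(\delta)$. We write $[f]_\alpha$ when $\mm(\delta)=\delta^\alpha$, so that $[f]_1=\|\nabla f\|_{L^\infty}$.

For a compact set $K\subset\R^3$, let $\hK$ be the union of $K$ and the bounded components of $\R^3\setminus K$.

\begin{definition}\label{def}
A \emph{tether} is a compact connected set $K\subset\R^3$ such that $\xi_0$ has no zero on $K$ and $|\hK|>0$. We set
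\[
\gamma(K):=\Big|\int_{\hK}\xi_0\,dx\Big|+\int_{\R^3\setminus\hK}|\xi_0|\,dx\ \le\ \Lambda .
\]
The datum is \emph{tethered} if there is a point $x_0$ with $\xi_0(x_0)\ne0$ such that
\begin{equation}\label{H}
\inf\Big\{\gamma(K)\,|\hK|^{-1/2}\ :\ K\text{ is a tether and }x_0\in\hK\Big\}=0 .
\end{equation}
\end{definition}

Each of the following conditions implies \eqref{H}.
\begin{enumerate}[(T1)]
\item Some component of $\{\xi_0\neq0\}$ has infinite volume. (Exhaust it by compact connected sets.)
\item $\xi_0$ has no zero on a sequence of spheres $\{|x|=R_j\}$ with $R_j\to\infty$. (Use these spheres.)
\item $\int\xi_0\,dx=0$, and there is a bounded domain $U$ with smooth connected boundary such that $\xi_0$ vanishes outside $U$ and has no zero in $U$ near $\rd U$. (Use inner parallel surfaces of $\rd U$, for which $\gamma\to0$.)
\end{enumerate}

\begin{theorem}\label{thm:main}
For every admissible tethered datum, the quantities
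\[
[\xi(t)]_\mm,\qquad[\nabla\Omega(t)]_\mm,\qquad\|u(t)\|_{H^s}
\]
diverge in density, for every modulus of continuity $\mm$ and every $s>3$. In particular, so do $\|\nabla\xi(t)\|_{L^\infty}$ and $\|\Omega(t)\|_{C^{1,\alpha}}$ for every $\alpha\in(0,1]$.
\end{theorem}

\begin{remark}
Four comments on this statement.
\begin{itemize}
\item (\emph{A hypothesis is needed}) There are traveling vortex rings of any finite order of smoothness with compactly supported vorticity \cite{VV}. Their norms are constant in time.
\item (\emph{Contrast with the plane}) The planar statement is false. A positive radial Gaussian vortex satisfies (T1) and is steady.
\item (\emph{The norms}) The counterpart of the planar vorticity gradient is $\nabla\xi$. It is controlled by $\nabla^2\Omega$, which is also the quantity considered in \cite{CJ1,GJZ}. We do not prove that $\|\nabla\Omega\|_{L^\infty}$ itself is unbounded.
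\item (\emph{Negative times}) All our results hold as $t\to-\infty$ as well, because $\xi(x',-z,-t)$ is again a solution.
\end{itemize}
\end{remark}

A lower bound on the tail of $\xi_0$ in a single cone gives a rate, whatever the datum looks like elsewhere.

\begin{theorem}\label{thm:rate}
Let the datum be admissible. Suppose that $|\xi_0(x)|\ge g(|x|)$ for all large $x$ in some nonempty open cone, and let $c,\sigma>0$ and $m>3$. Then the following bounds hold outside a set of times of density zero.
\begin{enumerate}[\upshape(a)]
\item If $g(R)=cR^{-m}$ and $0<\beta<1/(16m+10)$, then $\|\nabla\xi(t)\|_{L^\infty}\ge t^{\beta}$.
\item If $g(R)=ce^{-\sigma R^2}$ and $0<\beta<3/32$, then $\|\nabla\xi(t)\|_{L^\infty}\ge(\log t)^{\beta}$.
\end{enumerate}
\end{theorem}

Part (b) applies to $\xi_0=q(x)e^{-|x|^2}$ for every nonzero axisymmetric polynomial $q$, since the top-order part of $q$ is nonzero on some cone. The next theorem needs no connectedness at all.

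\begin{theorem}\label{thm:compact}
Let the datum be admissible, with $|\{\xi_0\ne0\}|=\infty$. Let $1\le p<\infty$ and let $\mathcal K\subset L^p(\R^3)$ be compact. Then the set
\[
\big\{t\ge0\ :\ \xi(\cdot+Z\mathbf e_z,t)\in\mathcal K\text{ for some }Z\in\R\big\}
\]
has density zero. In particular, the orbit is not precompact in $L^p$ modulo translations.
\end{theorem}

When the vorticity has one sign, a single tether of finite volume is enough, and there are no exceptional times. Let $\diam_zS$ denote the diameter of the projection of $S$ to the $z$-axis.

\begin{theorem}\label{thm:sign}
For each $N\ge1$ there are $c,\kappa,V>0$ with the following property. Let the datum be admissible, with $\xi_0\ge0$ and
\begin{equation}\label{N}
\max\{\Lambda,\ P,\ \|\xi_0\|_{L^\infty},\ E,\ E^{-1}\}<N .
\end{equation}
Suppose that some tether $K$ satisfies $|\hK|>V$ and $\|\xi_0\|_{L^2(\R^3\setminus\hK)}<\kappa$. Then
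\[
\diam_zX_t(K)\ge ct-\diam_zK\qquad\text{for all }t\ge0 .
\]
Moreover, for all $0<\alpha\le1$ and $s>3$,
\begin{equation}\label{signrate}
\liminf_{t\to\infty}\ t^{-\alpha/2}[\xi(t)]_\alpha>0,\qquad
\liminf_{t\to\infty}\ t^{-(s-2)/2}\|u(t)\|_{H^s}>0 .
\end{equation}
\end{theorem}

We now describe how large these classes of data are. Let $\mathcal S$ be the space of axisymmetric Schwartz functions and $\mathcal S_+$ its cone of nonnegative elements. For $m\ge4$, let $\mathcal X_m$ be the Banach space of axisymmetric $f\in C^3(\R^3)$ such that
\[
\|f\|_{\mathcal X_m}:=\sum_{j\le3}\big\|(1+|x|)^m\nabla^jf\big\|_{L^\infty}<\infty
\]
and $R^mf(R\,\cdot)$ converges uniformly on the unit sphere as $R\to\infty$. Every nonzero element of these spaces is the relative vorticity of an admissible datum.

\begin{corollary}\label{cor}
\begin{enumerate}[\upshape(a)]
\item The conclusions of Theorems \ref{thm:main} and \ref{thm:compact} hold on a dense $G_\delta$ subset of $\mathcal S$.
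\item The conclusions of Theorems \ref{thm:main}, \ref{thm:rate}\textup{(a)} and \ref{thm:compact} hold on an open and dense subset of $\mathcal X_m$.
\item The bounds \eqref{signrate} hold on an open and dense subset of $\mathcal S_+$, which contains every positive element.
\item For every axisymmetric $\xi_0\in C_c^\infty(\R^3)$ there are tethered data $\xi_{0,n}\in C_c^\infty(\R^3)$ with $u_{0,n}\to u_0$ in every $H^s$, $s\ge0$.
\end{enumerate}
\end{corollary}

\noindent\textbf{The underlying inequality.} The rates come from an estimate that holds for every solution. It limits the total time during which the gradient can stay below a given level.

\begin{theorem}\label{thm:ineq}
Let the datum be admissible, and let $K\subset\{|z|\le R\}$ be a tether with $|\xi_0|\ge\eta>0$ on $K$. Let $x_0\in\hK$ satisfy $a:=|\xi_0(x_0)|>0$. For $M>0$ put $B:=R+\Lambda M^2(\eta^{-3}+a^{-3})$. Then for all $T>0$, with an absolute constant $C$,
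\[
\big|\{t\in[0,T]:\|\nabla\xi(t)\|_{L^\infty}\le M\}\big|
\le\frac{C\Lambda M^8}{a^{11}}\bigg(\frac{\gamma(K)E^{1/2}}{|\hK|^{1/2}}\,T+\Lambda B+\frac{(E|\hK|)^{1/2}}{B}\bigg).
\]
\end{theorem}

\subsection{Ideas of the proof}

Two ideas come from \cite{GJZ}. First, the long-time position of a vortex can be read from a Lipschitz axial moment, whose derivative is essentially an energy. Second, a widely spread part of the vorticity moves slowly on average, so the core leaves it behind. In \cite{GJZ} the core is a thin nonnegative ring, the moment is $\int r^2\sqrt{1+(z-V_\e t)^2}\,w\,drdz$, and the speed $V_\e$ is known and large.

For a general solution, no core is given and no speed is known. Without a sign, $\int r^2|w|\,drdz$ can be unbounded, and the energy can escape to large radii \cite{CJ2,EY,DJMW}. So we do not try to follow a vortex.

\smallskip
\noindent\textbf{Smooth vortices cannot be slow.}

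\smallskip
\noindent\underline{1. A barrier at the slow speed.}
We use the moment $\int\phi_L(z)\,\xi\,dx$, where $\phi_L$ is nondecreasing, equals $z$ for $|z|\le L$, and is $O(L)$. Its derivative controls the integral of $(u^r/r)^2$ over $\{|z|\le L\}$, up to an error $E/L^2$. No sign is needed: positive rings move forward and negative rings move backward, so both increase the moment. With $L\approx vT$, the time average of this integral over $[0,T]$ is $O(v)$.

\smallskip
\noindent\underline{2. Detecting vorticity.}
A flow with $u^r=0$ is independent of $z$, and then $\xi\in L^1$ forces $\xi=0$. We make this quantitative. Any lump of vorticity that is not finely mixed produces a definite amount of $(u^r/r)^2$ nearby. Hence such a lump can lie in the slow region only for a fraction $O(v)$ of the time.

\smallskip
\noindent\textbf{A tether makes them slow.}
By conservation of energy, the material set $\hK$ always contains a particle whose average speed is at most $v=(E/|\hK|)^{1/2}$. At any time when $\xi$ obeys a given modulus of continuity, the tether has bounded axial extent. The lump around $X_t(x_0)$ is then within a bounded distance of that slow particle. This distance depends badly on the tether, but it does not affect densities. The amount of $(u^r/r)^2$ produced by the lump does not depend on the tether at all. We can therefore let $T\to\infty$ first, and vary the tether afterwards.

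\subsection{Literature on loss of smoothness}

\subsubsection{Planar flows}
Early results used the boundary of the domain \cite{Yu,Na,MSY}, and so does the double exponential growth of Kiselev and \v{S}ver\'ak \cite{KS}. Drivas, Elgindi and Jeong \cite{DEJ} obtained growth near stable steady states from the persistence of twisting. Alazard and Said \cite{AS} showed that suitable Sobolev norms are unbounded for a dense $G_\delta$ set of data on $\mathbb T^2$ and on $\R^2$. In the half-plane, the center of a nonnegative vorticity moves at a positive speed \cite{ISG}. Chen and Sun \cite{CS} studied linear growth of the gradient and of the support in that setting; their work is the nearest planar relative of Theorem \ref{thm:sign}.

\subsubsection{Axisymmetric flows}
Choi and Jeong \cite{CJ1} proved $t^{1/2}$ growth of $\nabla^2\Omega$ for perturbations of Hill's vortex. Guo, Jeong and Zhao \cite{GJZ} obtained the same rate for thin nonnegative rings that carry enough outlying vorticity. For anti-parallel data the vorticity itself grows \cite{CJ2,GMT,EY}, and the optimal rate $t^{4/3}$ is attained by the patches of \cite{DJMW}.

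\subsubsection{Virial identities}
Identity \eqref{flux} below is not new. Chae and Imanuvilov \cite{CI} used it with a fixed weight to construct weak solutions, and Jiu and Xin \cite{JX} used such identities to rule out steady flows. Egamberganov and Yao \cite{EY} used the unweighted form for anti-parallel flows, together with a lower bound for it that relies on their sign condition. Letting the scale of a virial weight grow with time is a familiar device for dispersive equations; see for example \cite{MP}. Lemma \ref{lem:core} is a crude form of the energy concentration argument of \cite{BCM,GJZ}.

\subsubsection{What is new here}
Theorems \ref{thm:main}, \ref{thm:rate} and \ref{thm:compact} need no sign, no reflection symmetry and no nearby special solution. To our knowledge they are the first results of this kind for axisymmetric flows in $\R^3$. Unlike a Baire category argument, they identify the data that grow, and they give divergence at most times rather than along a sequence. Theorem \ref{thm:sign} extends the rate of \cite{CJ1,GJZ} from special rings to an open and dense set of nonnegative data.

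\subsection{Notation}
\begin{itemize}
\item Points of $\HH=\{r>0\}\subset\R^2$ are written $y=(r,z)$, and $dy=drdz$. Integrals in $dx$ are over $\R^3$ and integrals in $dy$ are over $\HH$. Thus $\int|w|\,dy=\Lambda/2\pi$.
\item Constants in $\lesssim$ and $\gtrsim$ are absolute unless we say otherwise. For sets of times, $|\cdot|$ is outer Lebesgue measure.
\item We fix $\varphi\in C_c^\infty(\R^2)$ with $0\le\varphi\le1$, supported in $\{|y|\le1\}$ and equal to $1$ on $\{|y|\le\frac12\}$. We put $\varphi_{y_*,\delta}(y):=\varphi((y-y_*)/\delta)$.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec:barrier} develops the barrier estimate. Section \ref{sec:growth} derives all the results above from it, and Section \ref{sec:open} lists remaining questions. Two auxiliary estimates are proved in the appendix.

\section{The barrier estimate}\label{sec:barrier}

From now on the datum is admissible.

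\subsection{Preliminaries}

Let $J:=\rd_1\Omega_2-\rd_2\Omega_1=2\xi+r\rd_r\xi$. Integrating $\frac{d}{d\tau}[\tau^2\xi(\tau x',z)]=\tau J(\tau x',z)$ gives
\begin{equation}\label{J}
\xi(x',z)=\int_0^1\tau J(\tau x',z)\,d\tau .
\end{equation}
Hence $\xi(t)$ is bounded and uniformly continuous, and $[\xi]_\mm\lesssim[\nabla\Omega]_\mm$.

Since $\rd_tX_t=u(X_t,t)$ and $X_t$ preserves volume, Minkowski's inequality gives
\begin{equation}\label{slow}
\|X_t-\mathrm{id}\|_{L^2(\R^3)}\le E^{1/2}\,t .
\end{equation}
In particular, every compact set $S$ of positive volume contains a point $x$ with $|X_t(x)-x|\le(E/|S|)^{1/2}t$.

The complement of a horizontal slab consists of two unbounded connected sets. So a slab that contains a compact set $K$ also contains $\hK$. A homeomorphism of $\R^3$ maps bounded components of $\R^3\setminus K$ to bounded components of the complement of the image of $K$. Therefore
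\begin{equation}\label{hull}
\diam_zX_t(\hK)=\diam_zX_t(K).
\end{equation}

The central quantity is
\[
D(t;\zeta,\ell):=\int_{\{|z-\zeta|\le\ell\}}\Big(\frac{u^r}{r}\Big)^2dx=2\pi\int_{\{|z-\zeta|\le\ell\}}\frac{(u^r)^2}{r}\,dy .
\]
Because $|u^r/r|\le|\nabla u|$, it is finite and continuous in $(t,\zeta)$. We write $D(t)$ for the integral over all of $\R^3$.

\subsection{The truncated axial moment}

Fix $\chi\in C_c^1((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $L>0$ define
\[
\phi_L(z):=\int_0^z\chi(\zeta/L)^2\,d\zeta,\qquad
A_L(t):=\int\phi_L(z)\,\xi(x,t)\,dx=\int\phi_L(X^z_t(x))\,\xi_0(x)\,dx .
\]
The weight $\phi_L$ is $1$-Lipschitz, vanishes at $0$, and satisfies $|\phi_L|\le2L$.

\begin{lemma}\label{lem:virial}
We have $\int u^z\xi\,dx\ge D(t)$. Moreover, for all $L,T>0$,
\begin{equation}\label{barrier}
\frac12\int_0^TD(t;0,L)\,dt\le A_L(T)-A_L(0)+\frac{CET}{L^2}.
\end{equation}
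\end{lemma}

\begin{proof}
Incompressibility reads $\rd_zu^z=-\rd_ru^r-u^r/r$. It gives
\[
u^zw=\frac{(u^r)^2}{r}+\rd_z(u^ru^z)+\frac12\rd_r\big((u^r)^2-(u^z)^2\big).
\]
By the trace theorem $u^r,u^z\in H^1(\HH,dy)$, and $u^r=0$ on the axis. So for every $h\in C^1(\R)$ with $h$ and $h'$ bounded,
\begin{equation}\label{flux}
\int h(z)\,u^zw\,dy=\int h\,\frac{(u^r)^2}{r}\,dy+\frac12\int_\R h(z)\,u^z(0,z)^2\,dz-\int h'\,u^ru^z\,dy .
\end{equation}
The choice $h=1$ proves the first claim.

Now take $h=\phi_L'=\chi(z/L)^2$. The Lagrangian formula for $A_L$ shows that
\[
\dot A_L=\int h\,u^z\xi\,dx=2\pi\int h\,u^zw\,dy .
\]
By Young's inequality,
\[
|h'u^ru^z|\le\frac h2\,\frac{(u^r)^2}{r}+\frac{2\|\chi'\|_{L^\infty}^2}{L^2}\,r(u^z)^2 .
\]
Hence $\dot A_L\ge\frac12D(t;0,L)-CE/L^2$. Integrating in time gives \eqref{barrier}.
\end{proof}

\subsection{Detecting vorticity}

\begin{lemma}\label{lem:detect}
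Let $y_*=(\rho,\zeta)$ with $\rho\ge2\delta>0$. If $\big|\int w(y,t)\,\varphi_{y_*,\delta}(y)\,dy\big|\ge b>0$, then
\[
D\Big(t;\zeta,\frac{2\Lambda\delta}{b}\Big)\gtrsim\frac{b^3}{\Lambda\rho}.
\]
\end{lemma}

\begin{proof}
Put $g=\varphi_{y_*,\delta}$ and $\ell=\Lambda\delta/b$. Since $b\le\Lambda/2\pi$, we have $\ell\ge\delta$. Define
\[
\bar g(r,z):=\frac1\ell\int_0^\ell g(r,z-\tau)\,d\tau,\qquad
G(r,z):=\int_0^\ell\Big(1-\frac\tau\ell\Big)g(r,z-\tau)\,d\tau .
\]
An integration by parts in $\tau$ shows that $\rd_zG=g-\bar g$. In both integrals the integrand vanishes outside an interval of length $2\delta$. So $0\le\bar g\le2\delta/\ell$, and $|\nabla^jG|\lesssim\delta^{1-j}$ for $j\le2$. The first bound gives $|\int w\bar g\,dy|\le b/\pi$, and therefore
\[
\Big|\int w\,\rd_zG\,dy\Big|\ge\frac b2 .
\]

The function $G$ is supported in $Q=\{|r-\rho|\le\delta,\ |z-\zeta|\le2\ell\}$, a compact subset of $\HH$. Integrating by parts and using incompressibility, we find
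\[
\int w\,\rd_zG\,dy=-\int u^r\rd_z^2G\,dy-\int\rd_zu^z\,\rd_rG\,dy
=-\int u^r\Big(\rd_z^2G+\rd_r^2G-\frac1r\rd_rG\Big)dy .
\]
On $Q$ we have $\delta\le r\le2\rho$, so the last bracket is $O(\delta^{-1})$. By the Cauchy--Schwarz inequality,
\[
b^2\lesssim D(t;\zeta,2\ell)\,\rho\,\delta^{-2}|Q|\lesssim D(t;\zeta,2\ell)\,\frac{\rho\ell}{\delta}=D(t;\zeta,2\ell)\,\frac{\rho\Lambda}{b}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:point}
Suppose that $|\xi(x_*,t)|=a>0$ at a point $x_*$ of height $z_*$, and that $\osc_\delta\xi(t)\le a/2$. Then
\[
D\Big(t;z_*,\frac{C\Lambda}{a\delta^2}\Big)\gtrsim\frac{a^3\delta^8}{\Lambda}.
\]
\end{lemma}

\begin{proof}
Let $r_*\ge0$ be the distance from $x_*$ to the axis. Put $\rho=r_*+\delta/2$ and $y_*=(\rho,z_*)$. On the disc of radius $\delta/4$ about $y_*$, the function $\xi$ has one sign, $|\xi|\ge a/2$, and $r\ge\rho/2$. So Lemma \ref{lem:detect} applies with radius $\delta/4$ and $b=ca\rho\delta^2$, where $c$ is absolute. The claim follows because $\rho\ge\delta/2$.
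\end{proof}

\subsection{Times at which a tethered vortex is coherent}

\begin{proposition}\label{prop}
Let $K$ be a tether, let $x_0\in\hK$, and put $Z(t):=X_t^z(x_0)$. Let $c_*,B>0$ with $K\subset\{|z|\le B\}$. Let $\cG$ be the set of $t\ge0$ such that
\begin{equation}\label{good}
\diam_zX_t(K)\le B\qquad\text{and}\qquad D(t;Z(t),B)\ge c_* .
\end{equation}
Then for all $T>0$,
\[
c_*\,|\cG\cap[0,T]|\lesssim\frac{\gamma(K)E^{1/2}}{|\hK|^{1/2}}\,T+\Lambda B+\frac{(E|\hK|)^{1/2}}{B}.
\]
\end{proposition}

\begin{proof}
The set $\cG$ is closed and the right-hand side increases with $T$. We may therefore assume that $T\in\cG$. Put $v=(E/|\hK|)^{1/2}$ and $L=vT+3B$.

Let $t\in\cG\cap[0,T]$. By \eqref{slow}, some $x\in\hK$ has $|X_t^z(x)|\le B+vT$. By \eqref{hull} and \eqref{good}, it follows that $|Z(t)|\le2B+vT$. Hence $D(t;0,L)\ge c_*$, and \eqref{barrier} gives
\begin{equation}\label{step}
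c_*\,|\cG\cap[0,T]|\lesssim|A_L(T)|+|A_L(0)|+\frac{ET}{L^2}.
\end{equation}

Since $T\in\cG$, we have $|\phi_L(X_T^z(x))-\phi_L(Z(T))|\le B$ for all $x\in\hK$. Thus
\[
|A_L(T)|\le|\phi_L(Z(T))|\,\Big|\int_{\hK}\xi_0\,dx\Big|+\Lambda B+2L\int_{\R^3\setminus\hK}|\xi_0|\,dx\le2L\gamma(K)+\Lambda B .
\]
The same bound holds for $|A_L(0)|$, because $|\phi_L(z)|\le B$ on $\hK$. Finally, $L\gamma(K)\le\gamma(K)vT+3\Lambda B$ and $L^2\ge BvT$. Inserting these bounds into \eqref{step} completes the proof.
\end{proof}

\section{Filamentation and growth}\label{sec:growth}

\subsection{Loss of smoothness for vorticity of arbitrary sign}

A long tether must be thin, and this costs regularity.

\begin{lemma}\label{lem:thin}
Let $K$ be a tether with $|\xi_0|\ge\eta>0$ on $K$, and let $d:=\diam_zX_t(K)$.
\begin{enumerate}[\upshape(a)]
\item If $\osc_\delta\xi(t)\le\eta/2$, then $d\le\Lambda/(\eta\delta^2)$.
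\item For every $s>3$ we have $d^{(s-2)/2}\le C(s,\eta,\Lambda)\,\|u(t)\|_{H^s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X_t(K)$ is connected, its projection to the $z$-axis is an interval $I$ of length $d$. Each horizontal plane with height in $I$ contains a point where $|\xi|\ge\eta$. In case (a), it then contains a disc of radius $\delta$ on which $|\xi|\ge\eta/2$. So $\Lambda\ge\frac\pi2\eta\delta^2d$. Part (b) is proved in Appendix \ref{app:thin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x_0$ be as in \eqref{H}, and put $a=|\xi_0(x_0)|$ and $Z(t)=X_t^z(x_0)$. Fix $M>0$. Let $\cG_M$ be either $\{t\ge0:[\xi(t)]_\mm\le M\}$ or $\{t\ge0:\|u(t)\|_{H^s}\le M\}$. By \eqref{J}, it suffices to show that $\cG_M$ has density zero in both cases.

\smallskip
\noindent\textbf{Step 1. A lower bound that involves no choice of tether.}
We claim that there are $c_*,B_0>0$ such that
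\begin{equation}\label{lump}
D(t;Z(t),B_0)\ge c_*\qquad\text{for all }t\in\cG_M .
\end{equation}
In the first case, choose $\delta$ with $M\mm(\delta)\le a/2$ and apply Lemma \ref{lem:point} at $X_t(x_0)$.

In the second case, let $S$ be a closed ball centered at $x_0$ on which $|\xi_0|\ge a/2$. By Lemma \ref{lem:thin}(b), there is $d_0>0$ such that $X_t(S)\subset\{|z-Z(t)|\le d_0\}$ for all $t\in\cG_M$. Define $\e$ by $2\pi\e^2d_0=|S|/2$. Comparing volumes, we see that $X_t(S)$ contains a point with coordinates $y_*=(\rho,\zeta)$, where $\rho\ge\e$ and $|\zeta-Z(t)|\le d_0$. At this point $|w|\ge a\rho/2$.

Sobolev embedding gives $\|w(t)\|_{C^{1/2}(\HH)}\lesssim M$. Hence $\rho\lesssim M/a$. Also, there is $\delta\in(0,\e/2]$, independent of $t$, such that $w$ has one sign and $|w|\ge a\e/4$ on the disc of radius $\delta$ about $y_*$. Lemma \ref{lem:detect} now gives \eqref{lump}.

\smallskip
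\noindent\textbf{Step 2. Varying the tether.}
Let $K$ be any tether with $x_0\in\hK$. By Lemma \ref{lem:thin}, $\diam_zX_t(K)$ is bounded on $\cG_M$. So \eqref{good} holds on $\cG_M$ with the constant $c_*$ of Step 1 and some $B\ge B_0$ that depends on $K$. Proposition \ref{prop} yields
\[
\limsup_{T\to\infty}\frac{|\cG_M\cap[0,T]|}{T}\lesssim\frac{E^{1/2}}{c_*}\cdot\frac{\gamma(K)}{|\hK|^{1/2}} .
\]
The left-hand side and $c_*$ are independent of $K$. By \eqref{H}, the left-hand side is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Suppose that $\|\nabla\xi(t)\|_{L^\infty}\le M$. Lemma \ref{lem:thin}(a) with $\delta=\eta/2M$ gives $\diam_zX_t(K)\le4\Lambda M^2\eta^{-3}$. Lemma \ref{lem:point} with $\delta=a/2M$ gives
\[
D\big(t;X^z_t(x_0),C\Lambda M^2a^{-3}\big)\gtrsim\frac{a^{11}}{\Lambda M^8}.
\]
Now apply Proposition \ref{prop}, with an absolute multiple of $B$ in place of $B$.
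\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
In this proof, constants may depend on the datum and on $g$. Choose a closed circular cone $\mathcal C$ with nonempty interior, and $R_0\ge1$, such that $|\xi_0(x)|\ge g(|x|)$ on $\mathcal C\cap\{|x|\ge R_0\}$. For $R\ge2R_0$, the set $K=\mathcal C\cap\{R_0\le|x|\le R\}$ is a tether with $|\hK|\sim R^3$, and we may take $\eta=g(R)$. Fix $x_0\in\mathcal C$ with $|x_0|=R_0$.

For $M\ge1$, the number $B$ in Theorem \ref{thm:ineq} satisfies $R\le B\lesssim M^2g(R)^{-3}$. In particular $|\hK|^{1/2}/B\lesssim B$. Therefore
\[
\frac1T\big|\{t\in[0,T]:\|\nabla\xi(t)\|_{L^\infty}\le M\}\big|\lesssim\frac{M^8}{R^{3/2}}+\frac{M^{10}}{g(R)^3\,T}.
\]

In case (a), take $M=T^\beta$ and $R=T^\theta$, where $16\beta/3<\theta<(1-10\beta)/(3m)$. Such a $\theta$ exists because $\beta(16m+10)<1$. In case (b), take $M=(\log T)^\beta$ and $R=(\log T/6\sigma)^{1/2}$. Then $g(R)^{-3}\sim T^{1/2}$, and $8\beta<3/4$.

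In both cases the right-hand side tends to zero as $T\to\infty$. The theorem follows because $t^\beta$ and $(\log t)^\beta$ are increasing for $t\ge1$.
\end{proof}

\subsection{Loss of compactness}

Here tightness takes over the role of the tether.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $\cG$ be the set in the statement. For each $t\in\cG$, choose $Z(t)$ with $\xi(\cdot+Z(t)\mathbf e_z,t)\in\mathcal K$. After intersecting $\mathcal K$ with a closed set, we may assume that all its elements are axisymmetric and have norm $\|\xi_0\|_{L^p}>0$.

For each $f\in\mathcal K$ there are $y_*=(\rho,\zeta)$ and $\delta\le\rho/2$ with $\int rf\,\varphi_{y_*,\delta}\,dy\ne0$. This integral depends continuously on $f\in L^p$. By compactness, there are $b>0$ and finitely many such pairs $(y_*,\delta)$ such that, for each $f\in\mathcal K$, one of the integrals has modulus at least $b$. Lemma \ref{lem:detect} then provides $c_*,B_0>0$, depending only on $\mathcal K$ and $\Lambda$, such that
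\[
D(t;Z(t),B_0)\ge c_*\qquad\text{for all }t\in\cG .
\]

Let $v>0$ be arbitrary. Since $|\{\xi_0\neq0\}|=\infty$, there are $\eta,R>0$ and a measurable set $S\subset\{|\xi_0|\ge\eta,\ |x|\le R\}$ with $|S|\ge E/v^2$. Compact subsets of $L^p$ are tight, so there is $R'$ with
\[
\int_{\{|z|>R'\}}|f|^p\,dx\le\tfrac14\eta^p|S|\qquad\text{for all }f\in\mathcal K .
\]
For $t\in\cG$, it follows that $|X_t^z(x)-Z(t)|\le R'$ on at least three quarters of $S$. By \eqref{slow} and Chebyshev's inequality, $|X_t(x)-x|\le2vt$ on at least three quarters of $S$. Some point has both properties, so $|Z(t)|\le2vt+R+R'$.

Take $L=2vT+R+R'+B_0$. Then $D(t;0,L)\ge c_*$ on $\cG\cap[0,T]$. Since $|A_L|\le2L\Lambda$, estimate \eqref{barrier} gives
\[
\limsup_{T\to\infty}\frac{|\cG\cap[0,T]|}{T}\le\frac{16\Lambda v}{c_*}.
\]
Now let $v\to0$.
\end{proof}

\subsection{Nonnegative vorticity}

When $\xi\ge0$, conservation of impulse keeps the energy from escaping to large radii. A lump is then present at every time, however rough the solution has become. The following lemma is proved in Appendix \ref{app:core}.

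\begin{lemma}\label{lem:core}
If $\xi_0\ge0$ and \eqref{N} holds, then $D(t)\ge c_0$ for all $t$, where $c_0>0$ depends only on $N$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
Set $c=c_0/4N$, $\kappa=c_0/(2N^{1/2})$ and $V=N/c^2$. Let $Y_t(x):=X_t^z(x)-z$ be the axial displacement. By Lemmas \ref{lem:virial} and \ref{lem:core},
\[
\int Y_t\,\xi_0\,dx=\int_0^t\!\!\int u^z\xi\,dx\,d\tau\ge c_0t .
\]
By \eqref{slow}, the region outside $\hK$ contributes at most $\kappa N^{1/2}t=c_0t/2$ to the left-hand side. Since $\xi_0\ge0$ and $\Lambda<N$, we obtain $\max_{\hK}Y_t\ge2ct$. On the other hand, \eqref{slow} gives $\min_{\hK}Y_t\le(N/V)^{1/2}t=ct$. Together with \eqref{hull}, these two bounds show that $\diam_zX_t(K)\ge ct-\diam_zK$.

Let $\eta=\min_K\xi_0$. If $M=[\xi(t)]_\alpha$ is finite, then Lemma \ref{lem:thin}(a) with $\delta=(\eta/2M)^{1/\alpha}$ gives
\[
ct-\diam_zK\le\Lambda\eta^{-1}(2M/\eta)^{2/\alpha}.
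\]
This is the first bound in \eqref{signrate}. The second follows from Lemma \ref{lem:thin}(b).
\end{proof}

\subsection{Genericity}

\begin{proof}[Proof of Corollary \ref{cor}]
An axisymmetric function $\xi_0$ determines the divergence-free field $\Omega_0=\xi_0\,(-x_2,x_1,0)$ and the velocity $u_0=\nabla\times(-\Delta)^{-1}\Omega_0$. By Sobolev's inequality,
\begin{equation}\label{BS}
\|u_0\|_{H^{k+1}}\le C_k\big(\|\Omega_0\|_{L^{6/5}}+\|\Omega_0\|_{H^k}\big).
\end{equation}
This shows that nonzero elements of $\mathcal S$ and $\mathcal X_m$ give admissible data, and that $E$ is continuous on $\mathcal S$.

(a) Let $\mathcal O_k$ be the set of $\xi_0\in\mathcal S$ that have no zero on some shell $\{R\le|x|\le R+1\}$ with $R>k$. This set is open. It is dense because compactly supported functions are dense in $\mathcal S$, and adding $\e e^{-|x|^2}$ to one of them gives an element of $\mathcal O_k$. By Baire's theorem, $\bigcap_k\mathcal O_k$ is a dense $G_\delta$ set. Its elements satisfy (T2) and $|\{\xi_0\ne0\}|=\infty$.

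(b) The map $\xi_0\mapsto\lim_{R\to\infty}R^m\xi_0(R\,\cdot)$ is bounded and linear from $\mathcal X_m$ to the continuous functions on the sphere. It does not vanish at $(1+|x|^2)^{-m/2}$. So the complement of its kernel is open and dense. Each element of the complement satisfies $|\xi_0|\ge c|x|^{-m}$ far out in some open cone, and hence also (T1).

(c) Consider the set of $\xi_0\in\mathcal S_+$ that satisfy the hypotheses of Theorem \ref{thm:sign} for some $N$ and $K$. For fixed $N$ and $K$, those hypotheses are strict inequalities between continuous functions of $\xi_0$, so the set is relatively open. It contains every positive $\xi_0$: choose $N$ first, and then take $K$ to be a large sphere. Positive elements are dense in $\mathcal S_+$.

(d) After a small compactly supported perturbation, we may assume that $\Gamma:=\int\xi_0\,dx\neq0$. Choose an open ball about the origin that contains the support of $\xi_0$. Let $\psi$ be a smooth radial function that is positive in this ball, vanishes outside it, and has integral one. For $n\ge1$ put
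\[
\xi_{0,n}(x):=\xi_0(x)-\frac{\Gamma}{n}\,\psi\Big(x',\frac zn\Big).
\]
Then $\xi_{0,n}$ satisfies (T3), with $U$ an ellipsoid. The added vorticity is $O(n^{-1/6})$ in $L^{6/5}$ and $O(n^{-1/2})$ in each $H^k$. By \eqref{BS}, $u_{0,n}\to u_0$ in every $H^s$.
\end{proof}

\section{Open problems}\label{sec:open}

\noindent\textbf{Problem 1. The first derivative of the vorticity.}
Is $\|\nabla\Omega(t)\|_{L^\infty}$ unbounded for every tethered datum? Our argument allows the tether to stretch inside a thin tube around the axis, where $\nabla\xi$ is large but $r\nabla\xi$ need not be.

\medskip
\noindent\textbf{Problem 2. The exceptional times.}
Can the set of density zero be removed from Theorem \ref{thm:main}? The barrier estimate does not exclude rare returns to a smooth state.

\medskip
\noindent\textbf{Problem 3. Openness without a sign.}
Does the set of growing solutions contain an open and dense subset of $\mathcal S$? We have shown this in $\mathcal X_m$ and in $\mathcal S_+$. In $\mathcal S$, one would need a substitute for Lemma \ref{lem:core} that survives the transfer of energy to large radii.

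\appendix
\section{Two auxiliary estimates}

\subsection{Proof of Lemma \ref{lem:thin}(b)}\label{app:thin}

Put $\sigma=s-2>1$. We may assume that $d>0$ and $u(t)\in H^s$. Splitting the Fourier inversion formula at frequency $\lambda>0$ gives, for functions on $\R^2$,
\[
\|f\|_{L^\infty}\le C_\sigma\big(\lambda^2\|f\|_{L^1}+\lambda^{1-\sigma}\|f\|_{\dot H^\sigma}\big).
\]
For every $z\in I$, the slice $f=\xi(\cdot,z,t)$ has $\|f\|_{L^\infty}\ge\eta$. For $z$ in a subset of $I$ of measure at least $d/2$, it also has $\|f\|_{L^1}\le2\Lambda/d$. For these $z$, the choice $\lambda^2=\eta d/(4C_\sigma\Lambda)$ gives $\|f\|_{\dot H^\sigma}\ge\eta\lambda^{\sigma-1}/(2C_\sigma)$. Hence
\[
\int_\R\|\xi(\cdot,z,t)\|_{\dot H^\sigma(\R^2)}^2\,dz\ge c(s,\eta,\Lambda)\,d^{\sigma}.
\]

In two dimensions, $\|f(\tau\,\cdot)\|_{\dot H^\sigma}=\tau^{\sigma-1}\|f\|_{\dot H^\sigma}$. So \eqref{J} and Minkowski's inequality give $\|\xi(\cdot,z)\|_{\dot H^\sigma}\le\|J(\cdot,z)\|_{\dot H^\sigma}$ for almost every $z$. The integral above is therefore at most a constant times $\|J\|_{H^\sigma(\R^3)}^2\lesssim\|u(t)\|_{H^s}^2$. \qed

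\subsection{Proof of Lemma \ref{lem:core}}\label{app:core}

Fix $t$. By \eqref{N} and the conservation laws, $0\le w\le Nr$ and $\int(1+r^2)w\,dy\le N$. In particular $\Omega\in L^1\cap L^2$, and
\[
E=\frac1{4\pi}\iint\frac{\Omega(x_1)\cdot\Omega(x_2)}{|x_1-x_2|}\,dx_1dx_2 .
\]
Let $y_j=(r_j,z_j)$ be the meridional coordinates of $x_j$, let $\theta$ be the difference of their angles, and put $d=|y_1-y_2|$. Then $|x_1-x_2|^2=d^2+4r_1r_2\sin^2(\theta/2)$, so
\[
|x_1-x_2|\ge d^{1/2}(r_1r_2)^{1/4}|\sin(\theta/2)|^{1/2}.
\]
Integrating over the angles, we obtain
\begin{equation}\label{energy}
\frac1N\le E\lesssim\iint\frac{f(y_1)f(y_2)}{d^{1/2}}\,dy_1dy_2,\qquad f:=r^{3/4}w .
\end{equation}

We have $\|f\|_{L^1(dy)}\le N$. Since $f^{3/2}\le N^{1/2}r^{13/8}w$, we also have $\|f\|_{L^{3/2}(dy)}\le N$. Let $0<\e\le1$. By H\"older's inequality, uniformly in $y_1$,
\[
\int_{\{d<\e\}}\frac{f(y_2)}{d^{1/2}}\,dy_2\lesssim N\e^{1/6},\qquad
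\int_{\{d>1/\e\}}\frac{f(y_2)}{d^{1/2}}\,dy_2\le N\e^{1/2},\qquad
\int\frac{f(y_2)}{d^{1/2}}\,dy_2\lesssim N .
\]
Moreover, the integral of $f$ over $\{r<\e\}\cup\{r>1/\e\}$ is at most $2N\e^{3/4}$.

Let $Q$ be the set of pairs $(y_1,y_2)$ for which $r_1$, $r_2$ and $d$ all lie in $[\e,1/\e]$. The bounds above show that the complement of $Q$ contributes $O(N^2\e^{1/6})$ to \eqref{energy}. Fix $\e=\e(N)$ so small that this error can be absorbed in $1/N$. On $Q$ we have $(r_1r_2)^{3/4}d^{-1/2}\le\e^{-2}$, and hence
\[
\iint_Qw(y_1)w(y_2)\,dy_1dy_2\gtrsim\frac{\e^2}{N}.
\]

It follows that, for some $z_1$, the integral of $w$ over the rectangle $\{\e\le r\le1/\e,\ |z-z_1|\le1/\e\}$ is $\gtrsim\e^2N^{-2}$. Cover this rectangle by $O(\e^{-4})$ discs of radius $\e/4$ with centers in it. Since $w\ge0$, one of the centers $y_*=(\rho,\zeta)$ satisfies
\[
\int w\,\varphi_{y_*,\e/2}\,dy\gtrsim\e^6N^{-2},\qquad\e\le\rho\le1/\e .
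\]
Lemma \ref{lem:detect} with $\delta=\e/2$ now bounds $D(t)$ from below by a constant that depends only on $N$. \qed

\end{document}
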